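# Linearity of affine group schemes over Artinian rings, and the resolution property of thickenings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Conrad asked whether every smooth affine group scheme over the dual numbers $k[\varepsilon]$ is a closed subgroup of some $\mathrm{GL}_n$. We show that the answer is yes if $k$ has positive characteristic and no if $k$ has characteristic zero. More generally, we determine the rings over which all flat affine group schemes of finite type are linear, among all Artinian rings and all one-dimensional noetherian rings containing a field. The positive results follow from a theorem on algebraic stacks with affine stabilizers: the resolution property passes to every nilpotent thickening whose ideal is killed by a positive integer.

## 1. Introduction

Let $R$ be a noetherian ring. An *$R$-group* is a flat affine group scheme of finite type over $R$. A representation is *finite*, or *finite projective*, if its underlying $R$-module is. An $R$-group $G$

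* is *linear* if it is a closed subgroup of some $\mathrm{GL}_{n,R}$;
* has the *resolution property* if every finite representation is a quotient of a finite projective one.

The resolution property implies linearity (Lemma 2.2). It is also the condition needed for Tannakian duality with rigid objects. It is an axiom of the theory over Dedekind rings [DH], and it implies that $G$ is recovered from its finite projective representations [Sch, Theorem 1.3.2 and Corollary 7.5.2].

Hai, Nguyen and dos Santos [HNS] characterize faithfully flat homomorphisms by means of finite representations, and they suggest that a Tannakian formalism may exist over any noetherian ring. Whether there are enough finite projective representations is an old problem [SGA3, XI, Remark 4.3].

### Previous results

* Over a Dedekind domain, every group has the resolution property (Serre [Se]).
* Over a regular ring of dimension at most two, every group is linear [SGA3, VI$_B$, 13.2], and smooth groups with connected fibres have the resolution property (Thomason [Th]).
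* A reductive group is linear if and only if its radical torus is isotrivial (Thomason [Th], Gille [Gi]). Non-isotrivial tori are thus not linear, but they become linear on an étale cover. Simpson conjectured that every flat affine group scheme of finite type is linear étale locally [Si, Conjecture 10.4.2].

The problem has remained open even for smooth groups over the dual numbers, where it was posed by Conrad [Co, Remark 2.3.3]. The preprint [BR] announced a positive answer over all Artinian rings. Its key Theorem 4.1 truncates a coaction to finitely many basis vectors, which does not preserve coassociativity. Example 6.2 below is a counterexample to that theorem.

### New results

**Theorem A.** *Let $A$ be an Artinian local ring with residue field $k$.*

1. *If $\operatorname{char}k>0$, every $A$-group $G$ has the resolution property. In particular, $G$ is a closed subgroup of some $\mathrm{GL}_{n,A}$, with $\mathrm{GL}_{n,A}/G$ quasi-affine.*
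2. *If $\operatorname{char}k=0$ and $A\ne k$, there is a smooth $A$-group with special fibre $\mathbb G_a^2\times\mathbb G_m$ that is not linear over any faithfully flat $A$-algebra.*

Part 1 includes non-smooth groups and rings such as $\mathbb Z/p^r$.

A ring $R$ is *geometrically unibranch* if each strict henselization $R_{\mathfrak p}^{\rm sh}$ has a unique minimal prime. Equivalently, the normalization map of $\operatorname{Spec}R_{\rm red}$ is a universal homeomorphism. We count the zero ring as normal.

**Theorem B.** *For a noetherian ring $R$, consider the following conditions.*

* (i) *Every $R$-group has the resolution property.*
* (ii) *Every $R$-group is linear.*
* (iii) *Every smooth $R$-group with connected fibres is linear étale locally on $\operatorname{Spec}R$.*
* (iv) *$R$ is geometrically unibranch and $R\otimes\mathbb Q$ is normal.*

*Then* (i) ⇒ (ii) ⇒ (iii) ⇒ (iv). *If $\dim R\le1$, and $R$ is either a $\mathbb Q$-algebra or killed by a positive integer, all four conditions are equivalent.*

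For example, all groups over $\mathbb F_p[t^2,t^3]$ are linear. This fails over $\mathbb Q[t^2,t^3]$, and it fails over $k[[u,v]]/(uv)$ for every field $k$. Thus Simpson's conjecture is false, even over reduced bases and in every characteristic.

The main theorem concerns stacks. A noetherian algebraic stack has the *resolution property* if every coherent sheaf is a quotient of a vector bundle. It is *basic* if it is isomorphic to $[Y/\mathrm{GL}_n]$ for a quasi-affine scheme $Y$ and some $n\geq1$. For stacks with affine stabilizers these conditions are equivalent, by Totaro [To] and Gross [Gr].

**Theorem C.** *Let $X$ be a noetherian algebraic stack. Let $X_0\subset X$ be a closed substack defined by a nilpotent ideal that is killed by a positive integer. If $X_0$ is basic, then $X$ is basic.*

Theorem A(2), applied to classifying stacks, shows that the torsion hypothesis cannot be removed.

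### Method

The obstruction to lifting a vector bundle is a class $c$ in $H^2$. In characteristic $p$, Frobenius pullback removes the obstruction, but it destroys faithfulness on stabilizers. We instead construct a vector bundle $\mathcal S$ of positive rank such that $c\otimes\mathrm{id}_{\mathcal S}=0$. In characteristic zero the trace makes this impossible unless $c=0$.

The construction combines two classical ideas. The Frobenius argument of Peskine and Szpiro [PS] shows that a suitable frame bundle has cohomological dimension at most one modulo $p$. Haboush's proof of geometric reductivity [Ha] then approximates the functions on this frame bundle by endomorphisms of Steinberg modules.

We do not prove (iv) ⇒ (ii) in general. In particular, we do not settle the case of regular rings of dimension at least three, or that of singular one-dimensional unibranch rings of mixed characteristic.

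## 2. Preliminaries

We use the following published results.

**(F1)** A noetherian algebraic stack is basic if and only if it has affine stabilizers at closed points and has the resolution property. A basic stack has affine diagonal. [Gr, Theorem A]

**(F2)** Every representation of a flat affine group scheme over a noetherian ring is the union of its finite subrepresentations. Over a Dedekind domain or a field, every finite representation is a quotient of a finite projective one. [Se, Propositions 2 and 3]

**(F3)** If $H$ is a reductive closed subgroup scheme of $\mathrm{GL}_{n,\mathbb Z}$, then $\mathrm{GL}_{n,\mathbb Z}/H$ is affine. [Al, Theorems 9.4.1 and 9.7.5]

**(F4)** Let $q$ be a power of $p$. The induced module $H^0((q-1)\rho)$ of $\mathrm{SL}_{n,\mathbb F_p}$, called the Steinberg module, is absolutely simple. [Ja, II.3.18–3.19]

Throughout §§2–4, $H$ denotes a finite product of general linear groups over $\mathbb Z$. Let $\pi:Y\to X$ be an $H$-torsor. For a representation $W$ of $H$, write $W_Y$ for the quasi-coherent sheaf on $X$ obtained by descent from $W\otimes_{\mathbb Z}\mathcal O_Y$. This construction commutes with tensor products and colimits. For the regular representation it gives $\mathbb Z[H]_Y=\pi_*\mathcal O_Y$. We write $\operatorname{Fr}(\mathcal V)$ for the frame bundle of a vector bundle $\mathcal V$.

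**Lemma 2.1.** *Suppose that $Y$ is a quasi-affine scheme, $W$ is finite free over $\mathbb Z$, and $H\to\mathrm{GL}(W)$ is a closed immersion. Then $\operatorname{Fr}(W_Y)$ is a quasi-affine scheme.*

*Proof.* The morphism $X\to BH$ is quasi-affine, because its base change to $\operatorname{Spec}\mathbb Z$ is $Y$. The morphism $BH\to B\mathrm{GL}(W)$ is affine by (F3). So the composite is quasi-affine, and its base change to $\operatorname{Spec}\mathbb Z$ is $\operatorname{Fr}(W_Y)$. ∎

**Lemma 2.2.** *For an $R$-group $G$, the following are equivalent:*

1. *$G$ has the resolution property;*
2. *$BG$ is basic;*
3. *$G$ is a closed subgroup of some $\mathrm{GL}_{n,R}$, with $\mathrm{GL}_{n,R}/G$ a quasi-affine scheme.*

*Proof.* The stack $BG$ is algebraic and noetherian, with affine stabilizers. Its coherent sheaves are the finite representations of $G$. Hence (1) ⇔ (2) by (F1). Also (3) ⇒ (2), since $\mathrm{GL}_{n,R}/G\to BG$ is a $\mathrm{GL}_n$-torsor.

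Assume (2), and let $V$ be a finite projective representation of constant rank whose frame bundle is quasi-affine. Choose a module $V'$, with trivial action, such that $V\oplus V'\cong R^n$. The torsor $\operatorname{Fr}(V)\times_{BG}\operatorname{Fr}(V')$ is affine over $\operatorname{Fr}(V)$, hence quasi-affine. By Lemma 2.1,
$$Q=\operatorname{Fr}(V\oplus V')=[\mathrm{GL}_{n,R}/G]$$
is a quasi-affine scheme. The homomorphism $G\to\mathrm{GL}_{n,R}$ is a base change of the section $\operatorname{Spec}R\to Q$ given by the identity matrix. As $Q$ is separated, it is a closed immersion. ∎

## 3. Killing cohomology classes with vector bundles

### 3.1. A torsor of cohomological dimension at most one

Fix $d\ge1$. Let $\Delta_0,\dots,\Delta_d$ be the signed maximal minors of the generic $(d+1)\times d$ matrix. Let
$$\mathcal M=\bigcup_j D(\Delta_j)\subset\mathbb A_{\mathbb Z}^{d(d+1)}$$
be the scheme of matrices of rank $d$. The next lemma is a case of the vanishing theorem of [PS], and we recall the proof.

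**Lemma 3.1.** *If $\mathcal F$ is a quasi-coherent sheaf on $\mathcal M$ killed by a prime $p$, then $H^i(\mathcal M,\mathcal F)=0$ for $i\ge2$.*

*Proof.* Let $P$ be the polynomial ring over $\mathbb F_p$ in the matrix entries, and let $\mathfrak a=(\Delta_0,\dots,\Delta_d)\subset P$. The Hilbert–Burch resolution is
$$0\to P^d\to P^{d+1}\to P\to P/\mathfrak a\to0.$$
Frobenius is flat on $P$. Therefore, for each power $q$ of $p$, the quotient of $P$ by $\mathfrak a^{[q]}=(\Delta_0^q,\dots,\Delta_d^q)$ also has projective dimension at most two. The ideals $\mathfrak a^{[q]}$ are cofinal with the powers of $\mathfrak a$.

The sheaf $\mathcal F$ is the restriction to $\mathcal M_{\mathbb F_p}$ of the sheaf associated with a $P$-module $N$. For $i\geq2$,
$$H^i(\mathcal M,\mathcal F)=H^{i+1}_{\mathfrak a}(N)=\varinjlim_q\operatorname{Ext}^{i+1}_P(P/\mathfrak a^{[q]},N)=0.\qquad∎$$

**Proposition 3.2.** *Let $X$ be a basic noetherian stack. There is a torsor $\pi:Y\to X$ under a group $H=\mathrm{GL}_n\times\mathrm{GL}_d$ such that:*

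1. *$Y$ is a quasi-affine scheme;*
2. *$H^i(Y,\mathcal F)=0$ for all $i\ge2$ and all quasi-coherent $\mathcal F$ killed by a prime.*

*Proof.* Write $X=[Y_1/\mathrm{GL}_n]$ with $Y_1$ quasi-affine, and put $C=\Gamma(Y_1,\mathcal O)$. By flat base change, $\mathrm{GL}_n$ acts on $\operatorname{Spec}C$, and the open immersion $Y_1\subset\operatorname{Spec}C$ is equivariant.

Let $J\subset C$ be the radical ideal of the complement of $Y_1$. The complement is invariant and $(C/J)\otimes\mathbb Z[\mathrm{GL}_n]$ is reduced, so $J$ is a subrepresentation of $C$.

Choose finitely many elements of $J$ whose nonvanishing loci cover $Y_1$. By (F2) they lie in the image of an equivariant map $U\to J$, where $U$ is a finite free representation over $\mathbb Z$. After adding trivial summands that map to zero, we may assume that $U$ has rank $d+1\ge2$. Let $f_0,\dots,f_d\in J$ be the images of a basis. The affine opens $D(f_j)\subset\operatorname{Spec}C$ lie in $Y_1$ and cover it.

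The equivariant surjection $U\otimes\mathcal O_{Y_1}\to\mathcal O_{Y_1}$ descends to $X$. Its kernel there is a vector bundle $\mathcal K$ of rank $d$. Put
$$Y=Y_1\times_X\operatorname{Fr}(\mathcal K).$$
This is a $\mathrm{GL}_n\times\mathrm{GL}_d$-torsor over $X$, and it is affine over $Y_1$. Hence $Y$ is quasi-affine, and each open $Y_{f_j}$ is affine.

On $Y$ the bundle $\mathcal K$ is trivialized, so there is an exact sequence
$$0\to\mathcal O_Y^d\xrightarrow{\ M\ }\mathcal O_Y^{d+1}\xrightarrow{(f_0,\dots,f_d)}\mathcal O_Y\to0.$$
The matrix $M$ defines a morphism $\mu:Y\to\mathcal M$. The row $(\Delta_j(M))_j$ is another surjection $\mathcal O_Y^{d+1}\to\mathcal O_Y$ that vanishes on the image of $M$. It therefore equals $(f_j)_j$ times a unit.

Consequently $\mu^{-1}(D(\Delta_j))=Y_{f_j}$ for every $j$, and $\mu$ is affine. Thus $H^i(Y,\mathcal F)=H^i(\mathcal M,\mu_*\mathcal F)$, and Lemma 3.1 applies. ∎

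### 3.2. Steinberg modules

The following lemma is the central step of [Ha], in the form we need.

**Lemma 3.3.** *Let $k=\mathbb F_p$. Let $N$ be a finite-dimensional representation of $H_k$, and let $v\in N$ be a nonzero invariant vector. There are a nonzero finite free representation $S$ of $H$ over $\mathbb Z$ and an $H_k$-equivariant linear map*
$$N\to\operatorname{End}_k(S/pS)$$
*that sends $v$ to the identity.*

*Proof.* Let $T\subset H_k$ be the diagonal torus. Choose a $T$-invariant linear form $\ell$ on $N$ with $\ell(v)=1$. For $w\in N$, put $f_w(h)=\ell(h^{-1}w)$. Then $w\mapsto f_w$ is an equivariant map $N\to k[H_k/T]$, and $f_v=1$.

Suppose first that $H=\mathrm{GL}_n$. Let $\mathcal B$ be the scheme of complete flags $F_\bullet$ in $\mathcal O^n$ over $\mathbb Z$. Define equivariant line bundles
$$L=\bigotimes_{i=1}^{n-1}\det(\mathcal O^n/F_i),\qquad L'=\bigotimes_{i=1}^{n-1}\det(F_i)^{-1}.$$
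For a pair of flags $(F_\bullet,F'_\bullet)$, take the product of the determinants of the maps $F'_{n-i}\to\mathcal O^n/F_i$. This defines an invariant section $\sigma$ of $L\boxtimes L'$ on $\mathcal B_k\times\mathcal B_k$. Its nonvanishing locus is the scheme of pairs of opposite flags, which is $H_k/T$. For general $H$, take the products of these objects over the factors.

It follows that $k[H_k/T]$ is the increasing union of the subrepresentations
$$\sigma^{-m}\bigl(H^0(\mathcal B_k,L^m)\otimes H^0(\mathcal B_k,L'^m)\bigr).$$
Choose $m=q-1$, with $q$ a power of $p$, so large that this subspace contains every $f_w$.

On a factor $\mathrm{GL}_n$, the two spaces of sections are the induced modules with highest weights
$$(q-1)(n-1,\dots,1,0)\quad\text{and}\quad(q-1)(0,-1,\dots,1-n).$$
Both restrict to the Steinberg module of $\mathrm{SL}_n$, so both are absolutely simple by (F4). Their highest weights show that they are dual to each other. These properties pass to exterior tensor products over the factors of $H$.

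Put $\bar S=H^0(\mathcal B_k,L^{q-1})$. We obtain an equivariant map
$$N\to\bar S\otimes\bar S^\vee=\operatorname{End}_k(\bar S),\qquad w\mapsto\sigma^{q-1}f_w.$$
The image of $v$ is nonzero and invariant. By Schur's lemma it is a nonzero scalar, and we rescale the map so that it is the identity.

Finally, put $S=H^0(\mathcal B,L^{q-1})$. This is a nonzero finite free $\mathbb Z$-module. The natural map $S/pS\to\bar S$ is injective, so it is an isomorphism because $\bar S$ is simple. ∎

**Proposition 3.4.** *Let $\pi:Y\to X$ and $H$ be as in Proposition 3.2. Let $\mathcal F$ be a quasi-coherent sheaf on $X$ killed by a prime $p$, and let $c\in H^i(X,\mathcal F)$ with $i\ge2$. There is a nonzero finite free representation $S$ of $H$ over $\mathbb Z$ such that*
$$c\otimes\mathrm{id}=0\quad\text{in}\quad H^i(X,\mathcal F\otimes\operatorname{End}(S)_Y).$$

*Proof.* Since $p\mathcal F=0$, we have $\mathcal F\otimes W_Y=\mathcal F\otimes(W/pW)_Y$ for every representation $W$. Since $\pi$ is affine,
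$$H^i(X,\mathcal F\otimes\mathbb F_p[H]_Y)=H^i(X,\mathcal F\otimes\pi_*\mathcal O_Y)=H^i(Y,\pi^*\mathcal F)=0.$$

The stack $X$ has affine diagonal. Its quasi-coherent cohomology is therefore computed by the Čech complex of a smooth affine cover, and so commutes with filtered colimits.

Now $\mathbb F_p[H]$ is the filtered union of its finite-dimensional subrepresentations $N$ containing $1$. For one such $N$, the class $c\otimes1$ vanishes in $H^i(X,\mathcal F\otimes N_Y)$. Apply the map given by Lemma 3.3 for $v=1$. ∎

## 4. Proof of Theorem C

Let $I$ be the ideal of $X_0$. Suppose that $p_1\cdots p_r$ kills $I$, where the $p_i$ are primes, not necessarily distinct. The ideals $p_1\cdots p_iI^j+I^{j+1}$ form a finite filtration of $I$. By induction along this filtration, we may assume that
$$I^2=0\quad\text{and}\quad pI=0$$
for a prime $p$. We regard $I$ as a coherent sheaf on $X_0$.

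Apply Proposition 3.2 to $X_0$. This gives a torsor $Y\to X_0$ under $H=\mathrm{GL}_n\times\mathrm{GL}_d$. Let $\mathfrak h$ be the Lie algebra of $H$, with the adjoint action.

**Step 1: the obstruction class.** We recall the standard obstruction theory for torsors. Since $H$ is smooth, liftings of $Y$ to $X$ exist locally in the smooth topology, and any two are locally isomorphic. The automorphisms of a lifting that induce the identity on $Y$ form the sheaf $I\otimes\mathfrak h_Y$. So the liftings form a gerbe on the lisse-étale site of $X$, banded by this sheaf. Its class
$$c\in H^2(X_0,I\otimes\mathfrak h_Y)$$
vanishes if and only if $Y$ lifts [Gir, IV.3.4].

Let $\varphi:H\to\mathrm{GL}(W)$ be a finite free representation. Extension of the structure group maps this gerbe to the gerbe of liftings of $W_Y$, and it induces $d\varphi$ on bands. Hence the vector bundle $W_Y$ lifts to $X$ if and only if
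$$d\varphi(c)=0\quad\text{in}\quad H^2(X_0,I\otimes\operatorname{End}(W)_Y).$$

**Step 2: a bundle that lifts.** Apply Proposition 3.4 to $c$, and let $S$ be the resulting representation. Put
$$E=\mathbb Z\oplus\mathbb Z^n\oplus\mathbb Z^d,\qquad W=E\otimes S.$$
Here $H$ acts trivially on the first summand of $E$, and through its two standard representations on the others. Let $\varphi$ be the action on $W$. The map $d\varphi$ is the composite of the equivariant maps
$$\mathfrak h\longrightarrow\mathfrak h\otimes\operatorname{End}(S)\longrightarrow\operatorname{End}(W)$$
given by
$$\xi\mapsto\xi\otimes\mathrm{id}_S,\qquad \xi\otimes u\mapsto d\varphi(\xi)\circ(\mathrm{id}_E\otimes u).$$
The first map kills $c$, by the choice of $S$. Therefore $W_Y$ lifts to a vector bundle $\mathcal W$ on $X$.

**Step 3: the frame bundle over $X_0$.** The homomorphism $\varphi$ is a closed immersion. Indeed, for $h=(g_1,g_2)$ the matrix $\varphi(h)$ has diagonal blocks $h_S$, $g_1\otimes h_S$ and $g_2\otimes h_S$, where $h_S$ is the action of $h$ on $S$. Since
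$$g_i\otimes1=(g_i\otimes h_S)(1\otimes h_S^{-1}),$$
the entries of $g_i$ and $g_i^{-1}$ are polynomials in the entries of $\varphi(h)$ and $\varphi(h)^{-1}$. So $\varphi$ is surjective on coordinate rings. By Lemma 2.1, $Z_0=\operatorname{Fr}(W_Y)$ is a quasi-affine scheme.

**Step 4: the frame bundle over $X$.** The stack $Z=\operatorname{Fr}(\mathcal W)$ is a nilpotent thickening of the scheme $Z_0$. It is therefore a scheme [St, More on Morphisms of Stacks, "Thickenings"], and it is noetherian.

The ideal of $Z_0$ in $Z$ has square zero and is killed by $p$. For $f\in\Gamma(Z_0,\mathcal O)$, any two local lifts of $f$ thus have the same $p$-th power. These powers glue to a global function on $Z$ with the same nonvanishing locus as $f$.

As $Z_0$ is quasi-affine, such loci form a basis of the common topology of $Z_0$ and $Z$. Hence $Z$ is quasi-affine [EGA, II, 5.1.2], and $X=[Z/\mathrm{GL}(W)]$ is basic. ∎

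## 5. Positive results for groups

Applying Theorem C to $BG_{R/I}\subset BG$ and using Lemma 2.2 gives the following.

**Corollary 5.1.** *Let $I\subset R$ be a nilpotent ideal killed by a positive integer, and let $G$ be an $R$-group. If $G_{R/I}$ has the resolution property, then so does $G$.*

**Proof of Theorem A(1).** Let $p=\operatorname{char}k$. The maximal ideal of $A$ is nilpotent and is killed by a power of $p$. Over $k$, every finite representation is free. Apply Corollary 5.1. ∎

We use two facts about a ring extension $R\subset R'$ that induces a universal homeomorphism on spectra [St, Morphisms of Schemes, "Universal homeomorphisms of affine schemes"].

**(F5)** If $R$ is an $\mathbb F_p$-algebra, each $x\in R'$ satisfies $x^q\in R$ for some power $q$ of $p$.

**(F6)** If all residue field extensions are trivial and $R\ne R'$, there is $t\in R'\setminus R$ with $t^2,t^3\in R$.

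**Proposition 5.2.** *Let $R$ be a geometrically unibranch noetherian ring killed by a positive integer. Suppose that the normalization $R'$ of $R_{\rm red}$ is noetherian. If $G$ is an $R$-group and $G_{R'}$ has the resolution property, then so does $G$.*

*Proof.* By Corollary 5.1 we may assume that $R$ is reduced. Its local rings are then domains, so it is a finite product of domains. We may therefore assume that $R$ is a domain of characteristic $p$.

By Lemma 2.2 there is a closed embedding $G_{R'}\subset\mathrm{GL}_{n,R'}$ whose quotient $Q$ is quasi-affine and of finite type. The embedding, the quasi-affine scheme $Q$, and the $G$-torsor $\mathrm{GL}_{n,R'}\to Q$ are data of finite presentation. They descend to a finitely generated subalgebra
$$R_1=R[x_1,\dots,x_r]\subset R'$$
by [EGA, IV, 8.8.2, 8.10.5, 11.2.6]. So $G_{R_1}$ has the resolution property.

By (F5), choose a power $q$ of $p$ with $x_i^q\in R$ for all $i$. Put
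$$R_2=R[T_1,\dots,T_r]/(T_1^q-x_1^q,\dots,T_r^q-x_r^q).$$
This algebra is free of rank $q^r$ over $R$, and it surjects onto $R_1$. The $q$-th power of any element of $R_2$ lies in $R$. Since $R\to R_1$ is injective, every element of the kernel of $R_2\to R_1$ has $q$-th power zero. So this kernel is nilpotent, and $G_{R_2}$ has the resolution property by Corollary 5.1.

Let $M$ be a finite representation of $G$. Choose a finite projective representation $V$ of $G_{R_2}$ that surjects onto $M\otimes_RR_2$. Regard both as representations of $G$ over $R$. Then $V$ is finite projective and $M\otimes_RR_2\cong M^{\oplus q^r}$. Hence $V$ surjects onto $M$. ∎

## 6. Nonlinear groups

Our examples are central extensions by $\mathbb G_m$. The obstruction is a form of the classical determinant argument showing that the real Heisenberg group modulo a nontrivial discrete central subgroup is not linear.

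**Lemma 6.1.** *Let $B$ be a local ring, and let $G$ be a closed subgroup scheme of $\mathrm{GL}_{n,B}$ containing a central subgroup $\mathbb G_m$. Then $G$ has a character $\chi$ whose restriction to $\mathbb G_m$ is $s\mapsto s^N$ for some integer $N\ne0$.*

*Proof.* The weight spaces $V_j$ of $\mathbb G_m$ in $B^n$ are direct summands, hence finite free. They are $G$-stable because $\mathbb G_m$ is central. Some $V_j$ with $j\ne0$ is nonzero. Take $\chi=\det V_j$, so that $N=j\operatorname{rank}V_j$. ∎

### 6.1. Nilpotents in characteristic zero

**Example 6.2.** Let $\varepsilon\in R$ satisfy $\varepsilon^2=0$. Let $G_\varepsilon$ be the scheme $\mathbb A^2\times\mathbb G_m$ with multiplication
$$(x,y,s)(x',y',s')=(x+x',\ y+y',\ ss'(1+\varepsilon xy')).$$
The factor $1+\varepsilon xy'$ is a character in each of $(x,y)$ and $(x',y')$, so this is a group law. The group is smooth and affine, with fibres $\mathbb G_a^2\times\mathbb G_m$. The last factor is central.

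*If $B$ is a local $R$-algebra containing $\mathbb Q$ in which $\varepsilon\ne0$, then $(G_\varepsilon)_B$ is not linear.*

Indeed, the commutator of $(1,0,1)$ and $(0,1,1)$ is $(0,0,1+\varepsilon)$. A character as in Lemma 6.1 would give $1=(1+\varepsilon)^N=1+N\varepsilon$, which is false in $B$.

**Proof of Theorem A(2).** The ring $A$ contains $\mathbb Q$ and an element $\varepsilon\ne0$ with $\varepsilon^2=0$. Every local ring of a faithfully flat $A$-algebra is again faithfully flat over $A$, so $\varepsilon$ is nonzero in it. Take $G_\varepsilon$. ∎

### 6.2. A patching construction

Let $\Lambda=\Lambda_1\times_{\Lambda_0}\Lambda_2$, where all four rings are noetherian and $\Lambda_1\to\Lambda_0$ is surjective. We use Milnor patching in the following form [Fe, Theorem 2.2]. Base change is an equivalence from flat $\Lambda$-modules to pairs of flat modules over $\Lambda_1$ and $\Lambda_2$ with an isomorphism over $\Lambda_0$. The same holds for finite projective modules. This equivalence respects tensor products, so flat Hopf algebras and their homomorphisms can be patched.

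Let $Q$ be a smooth $\Lambda$-group with connected fibres, and let $\theta$ be a character of $Q_{\Lambda_0}$. Write $s_i$ for the second projection of $Q_{\Lambda_i}\times\mathbb G_m$. Patch these two groups over $\Lambda_0$ by the identity on $Q$ and the rule
$$s_2=\theta s_1.$$
Call the result $E(Q,\theta)$. The two central subgroups $\mathbb G_m$ patch to a central subgroup, since $\theta(1)=1$.

The coordinate ring of $E(Q,\theta)$ is $\bigoplus_{j\in\mathbb Z}L_j$, where
$$L_j=\{(f_1s_1^j,f_2s_2^j): f_i\in\Lambda_i[Q],\ f_1=\theta^jf_2\text{ in }\Lambda_0[Q]\}.\tag{1}$$
By Milnor patching over $\Lambda[Q]$, the module $L_1$ is invertible and $L_j=L_1^{\otimes j}$. Thus $E(Q,\theta)$ is a $\mathbb G_m$-torsor over $Q$. In particular, it is smooth and affine with connected fibres.

### 6.3. Two branches

Take
$$\Lambda=\mathbb Z[u,v]/(uv)=\mathbb Z[u]\times_{\mathbb Z}\mathbb Z[v],\qquad t=u+v.$$
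Let $Q$ be the Iwahori group scheme
$$Q=\operatorname{Spec}\Lambda[\alpha,\beta,\gamma,\delta]/(\alpha\delta-t\beta\gamma-1),$$
whose group law is that of the matrices $\begin{pmatrix}\alpha&\beta\\t\gamma&\delta\end{pmatrix}$. It is smooth by the Jacobian criterion. Its fibres are $\mathrm{SL}_2$ where $t\ne0$. Where $t=0$ they are $\mathbb G_m\times\mathbb A^2$ as schemes. Over $\Lambda_0=\mathbb Z$, the function $\alpha$ is a character. Put $G^{\rm node}=E(Q,\alpha)$.

**Lemma 6.3.** *Let $B$ be a local $\Lambda$-algebra in which neither $u$ nor $v$ is nilpotent. Then $G^{\rm node}_B$ is not linear.*

*Proof.* Otherwise, take $\chi$ and $N$ as in Lemma 6.1. Choose a prime $\mathfrak q\subset B$ with $u\notin\mathfrak q$. In the domain $B/\mathfrak q$ we have $v=0$ and $t\ne0$. Over this domain the group is $Q\times\mathbb G_m$, and $\chi s_1^{-N}$ is a character of $Q$. This character is trivial on the generic fibre $\mathrm{SL}_2$, hence trivial by flatness.

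In particular, $\chi=s_1^N$ over the residue field $k$ of $B$. By symmetry, $\chi=s_2^N$ over $k$. Both $u$ and $v$ vanish in $k$, so $s_2=\alpha s_1$ there. We obtain $\alpha^N=1$ in $k[Q]=k[\alpha^{\pm1},\beta,\gamma]$, a contradiction. ∎

### 6.4. A cusp in characteristic zero

Take
$$\Lambda=\mathbb Z[t^2,t^3]=\mathbb Z[t]\times_{\mathbb Z[t]/(t^2)}\mathbb Z.$$
Let $x$ be the coordinate on $\mathbb G_a$, and put $G^{\rm cusp}=E(\mathbb G_a,1+tx)$. Nontrivial extensions of $\mathbb G_a$ by $\mathbb G_m$ of this kind go back to Gabber; see [Ro, §2.2].

**Lemma 6.4.** *Let $B$ be a local $\mathbb Q$-algebra. Let $B\subset B'=B[t]$ be an extension with $B'$ reduced, $t^2,t^3\in B$ and $t\notin B$. Then $G^{\rm cusp}_B$ is not linear.*

*Proof.* Otherwise, take $\chi$ and $N$ as in Lemma 6.1. Over $B'$ the group is $\mathbb G_a\times\mathbb G_m$. Since $B'$ is reduced, $\mathbb G_a$ has no nontrivial character over $B'$. Hence $\chi=s_1^N$ over $B'$.

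The character $\chi$ is defined over $B$. By (1), the coefficient of $s_1^N$ therefore has the form
$$1=(1+Ntx)f+g,\qquad f\in B[x],\quad g\in t^2B'[x].$$
Since $B'=B+Bt$, the ideal $t^2B'$ of $B'$ is contained in $B$. Multiplying by $1-Ntx$ gives
$$1-Ntx=(1-N^2t^2x^2)f+(1-Ntx)g\in B[x].$$
So $Nt\in B$, and therefore $t\in B$, a contradiction. ∎

## 7. Proof of Theorem B

Lemma 2.2 gives (i) ⇒ (ii), and (ii) ⇒ (iii) is clear.

Assume (iii). Then every smooth $R$-group with connected fibres is linear over every strict henselization of $R$. We deduce (iv) in three steps.

**$R$ is geometrically unibranch.** Suppose that the noetherian ring $B=R_{\mathfrak p}^{\rm sh}$ has minimal primes $\mathfrak q_1,\dots,\mathfrak q_r$ with $r\ge2$. Choose
$$u\in(\mathfrak q_2\cap\dots\cap\mathfrak q_r)\setminus\mathfrak q_1,\qquad v\in\mathfrak q_1\setminus\mathfrak q_2.$$
These elements are not nilpotent. After replacing them by powers, we have $uv=0$.

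The elements and this relation come from an étale neighbourhood of $\mathfrak p$. By the local structure of étale maps [St, Tag 00UE], we may take this neighbourhood to be $(R_1)_g$, where $R_1=R[T]/(f)$ with $f$ monic. Multiplying $u$ and $v$ by powers of $g$, which is a unit in $B$, we may assume that $u,v\in R_1$ and $uv=0$ in $R_1$.

Let $G$ be the Weil restriction of $G^{\rm node}_{R_1}$ along the finite free extension $R\to R_1$. It is smooth and affine with connected fibres [CGP, A.5.2 and A.5.9].

The map $R_1\to B$ defines a section of the finite morphism $\operatorname{Spec}(R_1\otimes_RB)\to\operatorname{Spec}B$. This section lands in the étale locus, so it is an open and closed immersion. Hence $G^{\rm node}_B$ is a direct factor of $G_B$. By Lemma 6.3, $G_B$ is not linear, a contradiction.

**$R\otimes\mathbb Q$ is reduced.** Otherwise, clearing denominators gives $\varepsilon\in R$ with $\varepsilon^2=0$ whose image in $R\otimes\mathbb Q$ is nonzero. This image remains nonzero in some strict henselization of $R\otimes\mathbb Q$. Example 6.2 gives a contradiction.

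**$R\otimes\mathbb Q$ is normal.** Put $C=R\otimes\mathbb Q$, and suppose that its normalization $C'$ differs from $C$. By the first two steps, $C\subset C'$ induces a universal homeomorphism. Its residue field extensions are trivial, because the characteristic is zero. By (F6) there is $t\in C'\setminus C$ with $t^2,t^3\in C$.

Replace $t$ by a sufficiently divisible positive integer multiple. Then $t^2$ and $t^3$ lift to elements $b,c\in R$ with $b^3=c^2$. These define a map $\mathbb Z[t^2,t^3]\to R$, and so a group $G^{\rm cusp}_R$.

Choose a prime $\mathfrak p$ of $C$ with $t\notin C_{\mathfrak p}$. Put $B=C_{\mathfrak p}^{\rm sh}$ and $B'=C[t]\otimes_CB$. Since $B$ is faithfully flat over $C_{\mathfrak p}$, we have $B\subset B'$ and $t\notin B$. The ring $B'$ is reduced, being a filtered colimit of étale algebras over the reduced ring $C[t]$. Lemma 6.4 gives a contradiction. This proves (iii) ⇒ (iv).

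**The converse in dimension at most one.** Assume (iv) and $\dim R\le1$.

If $R$ is a $\mathbb Q$-algebra, it is normal. It is then a finite product of fields and Dedekind domains, and (i) follows from (F2).

Suppose that $R$ is killed by a positive integer. By the Krull–Akizuki theorem, the normalization of $R_{\rm red}$ is a finite product of fields and Dedekind domains. Condition (i) follows from (F2) and Proposition 5.2. ∎

## 8. Finite type is necessary

The results of [Se] and [HNS] allow group schemes that are not of finite type. The resolution property in Theorem A(1) does not extend to them.

**Proposition 8.1.** *For every field $k$, there is a flat affine group scheme over $A=k[\varepsilon]/(\varepsilon^2)$ with a finite representation that is not a quotient of a finite projective one.*

*Proof.* Let $G=\operatorname{Spec}A[x_1,x_2,\dots]$, with multiplication
$$(x\cdot y)_i=x_i+y_i+\varepsilon x_{i+1}y_{i+2}.$$
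This is a group law, because the last term is bilinear and $\varepsilon^2=0$.

Let $\varphi:G\to\mathrm{GL}_{n,A}$ be a representation, and put $D_i=(\partial\varphi/\partial x_i)(0)$. The entries of $\varphi$ involve finitely many variables, so $D_i=0$ for large $i$. Differentiating $\varphi(x)\varphi(y)=\varphi(x\cdot y)$ gives
$$[D_{i+1},D_{i+2}]=\varepsilon D_i.$$
If $D_{i+1}$ and $D_{i+2}$ are divisible by $\varepsilon$, their commutator is zero, so $D_i$ is divisible by $\varepsilon$. By descending induction, every $D_i$ vanishes modulo $\varepsilon$.

On the representation $k^2$ given by $\begin{pmatrix}1&x_1\\0&1\end{pmatrix}$, the operator $D_1$ is nonzero. So this representation is not a quotient of a finite free one. ∎
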